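# Global controllability of the relativistic Vlasov–Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the relativistic Vlasov–Maxwell system on $\mathbb T^d$, $d=2,3$, controlled by a source supported in an open set $\omega$. Under the geometric control condition we prove exact controllability between states of arbitrary size, in a time that is independent of the states and optimal up to a factor $6$. The assumptions on the states are necessary ones: the conserved quantities agree, and early blow-up can be avoided. The latter is automatic for smooth nonnegative data in dimension two. For an arbitrary open set we control the distribution function exactly and the field approximately, again for large data. We also prove that the geometric control condition is necessary for exact controllability.

## 1. Introduction

Let $d\in\{2,3\}$, $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, and let $\omega\subset\mathbb T^d$ be open and nonempty. Consider

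$$
\begin{gathered}
\partial_tf+\hat v\cdot\nabla_xf+(E+\hat v\times B)\cdot\nabla_vf=G,\\
\partial_tE-\operatorname{curl}B=-j_f,\qquad \partial_tB+\operatorname{curl}E=0,\\
\operatorname{div}E=\rho_f-M,\qquad \operatorname{div}B=0.
\end{gathered}\tag{1}
$$

Here $\hat v=v/\sqrt{1+|v|^2}$, $\rho_f=\int f\,dv$, $j_f=\int\hat vf\,dv$, and $M=\iint f$ is the constant ion background. The control $G$ is supported in $\omega$. For $d=2$, $E$ is planar and $B$ is normal to the plane. The speed of light is $1$. A general speed $c$ reduces to this case by scaling, and all times below are then divided by $c$.

### Previous results

To my knowledge, the best controllability results for (1) are those of Glass and Han-Kwan [GH2]. They concern $d=2$, large times and small distribution functions.

* If $\omega$ satisfies the geometric control condition (GCC), states that are small in $H^3$ can be joined exactly (their Theorem 1). They note that $B$ need not be small.
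* If $\omega$ contains a closed strip, and the initial magnetic field has nonzero mean and is suitably scaled, then $f$ alone can be steered between small data (their Theorems 2 and 3).

They leave open large data, arbitrary control sets, and whether GCC is needed.

Large-data results are known for Vlasov–Poisson [Gl, GH1], through a scaling that would change the speed of light in (1). Later work treats local control of kinetic–fluid systems [Mo] and optimal control by external currents [We].

### New results

Fix an integer $s\ge3$. Write $\|\cdot\|_k$ for the $H^k$ norm and $W=(E,B)$.

A *state* is a pair $u=(f,W)\in H^s(\mathbb T^d\times\mathbb R^d)\times H^s(\mathbb T^d)$, with $f$ compactly supported, that satisfies the last line of (1). Let $X^s=\bigcap_{k=0}^sC^k([0,T];H^{s-k})$. A *trajectory* of duration $T$ is a solution of (1) in $X^s$, with $f$ compactly supported and $G$ compactly supported in $[0,T]\times\omega\times\mathbb R^d$. Then $G\in X^{s-1}\subset H^{s-1}((0,T)\times\mathbb T^d\times\mathbb R^d)$, and the solution is determined by $G$ and its initial state.

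Along a trajectory, $M$ and $\int B$ are constant and $\partial_t\rho_f+\operatorname{div}j_f=0$. The map $u^\dagger=(f(x,-v),E,-B)$ reverses trajectories. Set

$$L=L(\omega)=\max_x\operatorname{dist}(x,\omega)<1,$$

and let $T_G$ be the supremum of the lengths of straight segments that miss $\omega$ (zero if there are none). Then $2L\le T_G$, and GCC means $T_G<\infty$.

Call a state *viable* if some trajectory of duration greater than $L$ starts from it. For example, it suffices that the uncontrolled solution exists beyond time $L$.

**Theorem 1.** *Let $u_0=(f_0,W_0)$ and $u_1=(f_1,W_1)$ be states of any size, with the same $M$ and the same $\int B$. Assume that $u_0$ and $u_1^\dagger$ are viable.*

*(a) If GCC holds and $T>6T_G$, a trajectory of duration $T$ joins $u_0$ to $u_1$.*

*(b) For arbitrary $\omega$ there is $T_*$, depending only on $\omega$, with the following property. For all $T>T_*$ and $\eta>0$, some trajectory starting from $u_0$ satisfies $f(T)=f_1$ and $\|W(T)-W_1\|_s\le\eta$.*

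The assumptions on $u_0,u_1$ are necessary for the conclusion of (a). So (a) characterizes the pairs of states that can be joined.

**Proposition 2.** *(i) Given $R,N$, there is $\kappa_0>0$ such that, for every speed of light $c\ge1$, all states with $\operatorname{supp}f\subset\{|v|\le R\}$, $\|W\|_s\le Nc$ and $\|f\|_s\le\kappa_0c^2$ are viable.*

*(ii) If $d=2$ and $s\ge5$, every state with $f\ge0$ is viable.*

Let $\mathcal H^s$ be the space of $H^s$ fields $(E,B)$ with zero divergences and zero means. For $h\in\mathcal H^s$ write $u+h=(f,W+h)$.

**Theorem 3.** *Let $0<T<T_G\le\infty$, and let $u_0,u_1$ be states. The set of $h\in\mathcal H^s$ such that a trajectory of duration $T$ joins $u_0$ to $u_1+h$ is meagre.*

**Corollary 4.** *Let $d=2$ and $s\ge5$. There is a time in which any two states with nonnegative distribution functions and the same $M$ and $\int B$ can be joined if and only if GCC holds. The infimum of such times lies in $[T_G,6T_G]$.*

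**Remarks.**

1. Theorem 1(a) and Proposition 2(i) contain [GH2, Theorem 1] and extend it to $d=3$. Here the smallness threshold depends on the momentum support, as in the construction of [GH2]. Equality of the means of $B$ is necessary, although it is not listed there.
2. Theorem 1(b) removes the strip and the nonzero magnetic field from [GH2, Theorems 2 and 3]. To apply it, complete $f_1$ to a state with its electrostatic field and $B_1=\int B_0$.
3. As in [GH2], $f$ may change sign during the control. This is unavoidable for a time independent of the data, since $f\ge0$ implies $|\frac d{dt}\int E|\le M$.
4. For general large data in dimension three, viability remains a hypothesis. Global regularity in three dimensions has been announced in [OA]. I do not use it, and have not checked whether it covers the periodic problem with an ion background.

**Method.** We inject beams of very large momentum, which move almost along light rays whatever the field is. By a support theorem, such beams can approximate any current on the whole torus after time $L$. We use them to override the self-consistent field and sweep the plasma into $\omega$, where it is removed. The beams are removed when they return to $\omega$.

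Driving all characteristics through $\omega$ is the idea of Coron's return method [Co], as used in [Gl, GH2]. The following device also comes from [Gl, GH2]. Fix a radial $Z_0\in C_c^\infty(\mathbb R^d)$ with $Z_0\ge0$ and $\int Z_0=1$. Let $Z$ be the multiple of $vZ_0$ with $\int\hat v\otimes Z\,dv=I$. Then $\sigma(x)Z_0+J(x)\cdot Z$ has charge density $\sigma$ and current $J$.

## 2. The Maxwell equations

Let $\mathcal M(E,B)=(\operatorname{curl}B,-\operatorname{curl}E)$ and $U(t)=e^{t\mathcal M}$, which is unitary on every $H^k$. Let $P$ be the orthogonal projection onto $\mathcal H^0$. At a frequency $\xi\in2\pi\mathbb Z^d\setminus\{0\}$, the symbol of $U(t)P$ is $\sum_\pm e^{\pm it|\xi|}\Pi_\pm(\xi)$, with smooth orthogonal projections $\Pi_\pm$ homogeneous of degree $0$. The map $\mathcal M:\mathcal H^{k+1}\to\mathcal H^k$ is an isomorphism.

**Lemma 5.** *Let $\mathcal R_\tau$ be the space of fields $-\int_0^\tau U(\tau-t)(\operatorname{curl}m,0)\,dt$, where $m\in X^{s+1}$ has compact support in $(0,\tau)\times\omega$. If $\tau>2L$, then $\mathcal R_\tau$ is dense in $\mathcal H^s$. If $\tau>T_G$, then $\mathcal R_\tau=\mathcal H^s$.*

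*Proof.* For a field $Y$, write $(E_Y,B_Y)(t)=U(t-\tau)Y$. If $Y\in\mathcal H^{-s}$ annihilates $\mathcal R_\tau$, then $\operatorname{curl}E_Y=0$ on $(0,\tau)\times\omega$. This function solves the wave equation. By Holmgren's theorem it vanishes where $|t-\tau/2|+\operatorname{dist}(x,\omega)<\tau/2$, hence everywhere if $\tau>2L$. Thus $Y=0$.

Let $\tau>T_G$. The wave observability theorem [RT, BLR] gives $0\le a\in C_c^\infty((0,\tau)\times\omega)$ such that $\|\phi(\tau)\|_0^2+\|\partial_t\phi(\tau)\|_{-1}^2\le C\iint a|\phi|^2$ for all free waves $\phi$. Applied to $B_Y$, this shows that

$$\Gamma_aY=\int_0^\tau U(\tau-t)P(0,aB_Y)\,dt$$

is coercive, hence invertible, on $\mathcal H^0$.

Conjugating $\Gamma_a$ by a spatial translation just translates $a$. The conjugate and its inverse therefore depend smoothly on the translation, in operator norm. It follows that $\Gamma_a^{-1}$ preserves $\mathcal H^k$ for every integer $k\ge0$ (compare [DL]). To reach $Y_1\in\mathcal H^s$, take $Y=-\Gamma_a^{-1}\mathcal M^{-1}Y_1$ and $m=aB_Y$, and use $\mathcal MP(0,m)=(\operatorname{curl}m,0)$. ∎

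The next lemma is a form of the nonresonant smoothing of [GSt, BGP].

**Lemma 6.** *Let $f,W,S\in C([0,T];H^s)$, with $f$ supported in $|v|\le R$. Suppose $f$ solves the first equation of (1) with source $S$. Then*

$$\Big\|\int_0^TU(T-t)P(j_f,0)\,dt\Big\|_{s+1}\le C_{R,T}\sup_t\big((1+\|W\|_s)\|f\|_s+\|S\|_s\big).$$

*Proof.* Let $K=E+\hat v\times B$, and denote Fourier coefficients in $x$ by a subscript $\xi\ne0$. With $\varphi=\pm|\xi|+\xi\cdot\hat v$, the equation gives

$$i\varphi\, e^{\mp it|\xi|}f_\xi=-\partial_t\big(e^{\mp it|\xi|}f_\xi\big)+e^{\mp it|\xi|}\big(S_\xi-\operatorname{div}_v(Kf)_\xi\big).$$

For $|v|\le R$ we have $|\hat v/\varphi|+|\nabla_v(\hat v/\varphi)|\le C_R/|\xi|$. Multiply by $\hat v/(i\varphi)$, integrate in $(t,v)$, and integrate by parts. Then sum over $\xi$, using $\|Kf\|_{L^2_vH^s_x}\le C\|W\|_s\|f\|_s$. ∎

**Proof of Theorem 3.** Take a segment $\Sigma=\{x_0+t\theta:0\le t\le T\}$, $|\theta|=1$, that misses $\omega$. Choose smooth functions $\kappa_n$ that vanish near $\Sigma$ and equal $1$ at distance at least $1/n$ from it.

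Given a trajectory, $(1-\kappa_n)G=0$ for some $n$. Then $(1-\kappa_n)f$ solves the Vlasov equation with source $-(\hat v\cdot\nabla\kappa_n)f$. By Lemma 6, $PW(T)-U(T)PW_0$ lies in the range of the bounded operator

$$\Phi_n:\mathcal H^{s+1}\times L^2(0,T;H^s)\to\mathcal H^s,\qquad \Phi_n(Y,J)=Y+\int_0^TU(T-t)P(\kappa_nJ,0)\,dt .$$

By the open mapping theorem, this range is meagre unless $\Phi_n$ is onto. If it were onto, duality would give

$$\|Y\|_{-s}\le C\big(\|Y\|_{-s-1}+\|\kappa_nU(t)Y\|_{L^2(0,T;H^{-s})}\big),\qquad Y\in\mathcal H^{-s},\tag{2}$$

also for complex $Y$.

Take $0\neq b\in C_c^\infty(\mathbb R^d)$ and a unit vector $w$ in the range of $\Pi_-(\theta)$. Put

$$\phi_N(x)=\sum_{\xi\in2\pi\mathbb Z^d}b\big(N^{-1/4}(\xi-N\theta)\big)e^{i\xi\cdot x},\qquad Y_N=\Pi_-(D)\big(w\,\phi_N(\cdot-x_0)\big).$$

On the frequencies involved, $|\xi|=\xi\cdot\theta+O(N^{-1/2})$ and $\Pi_-(\xi)w=w+o(1)$. Hence, uniformly on $[0,T]$,

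$$U(t)Y_N=w\,\phi_N(\cdot-x_0-t\theta)+o(\|Y_N\|_{-s})\quad\text{in }H^{-s}.$$

By Poisson summation, $\phi_N=O(N^{-\infty})$ away from $0\in\mathbb T^d$, whereas $\|Y_N\|_{-s}\gtrsim N^{-s}$. So the right side of (2) is $o(\|Y_N\|_{-s})$, a contradiction. All the ranges are therefore meagre, and so is their union. ∎

## 3. Beams approximate any current

Support theorems for the light ray transform were proved by analytic microlocal methods in [Ste, Ra]. We give an elementary proof of the version we need. Its last step is Strichartz's moment argument [Str].

**Lemma 7.** *Let $r>0$, and let $A\in C^\infty(\mathbb R^{1+d};\mathbb R^d)$ vanish for $|x|\le r$ and for $t\ge T$. Suppose that*

$$\int_0^\infty A(t+\lambda,x+\lambda\theta)\cdot\theta\,d\lambda=0\qquad(t>0,\ |x|<r,\ |\theta|=1).$$

*Then $A=0$ on $\{t>|x|\}$.*

*Proof.* Let $a_0$ be the infimum of those $a>0$ for which $A=0$ on $\{t-|x|\ge a\}$. It is finite. Suppose $a_0>0$. Put $\delta=\min(a_0,r)/10$, choose $a\in(a_0,a_0+\delta)$, and move the origin of time to $a$. Now $A$ is supported in $\{|x|-t\ge a-a_0\}$, and the hypothesis holds for $t>-10\delta$. We show that $A=0$ on $\{|x|-t<\delta\}$, which contradicts the definition of $a_0$.

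Let $\alpha=\sum A_i\,dx_i$. Let $\beta$ be $\alpha$ times a smooth function of $|x|-t$ that equals $1$ on $(-\infty,4\delta]$ and $0$ on $[5\delta,\infty)$. Write $z=(t,x)$ and $Q(z)=|x|^2-t^2$, with bilinear form $\langle\cdot,\cdot\rangle$. The smooth form $\beta$ has compact support in $\Omega=\{Q>0\}$ and vanishes for $t<5\delta$.

*Hyperboloids.* Let $k=(k_0,k')$ satisfy $Q(k)>0$ and $|k|<\delta$ (Euclidean norm). Set $H_k=\{Q(z-k)=Q(k)\}$. A null line in $H_k$ has the form $(k_0+\lambda,y+\lambda\theta)$ with $|y-k'|^2=Q(k)$, so $|y|<2\delta$. For $\lambda\le0$, $\beta$ vanishes on this line. For $\lambda\ge0$ we have $|x|-t<3\delta$, so $\beta=\alpha$. Hence $\beta$ has zero integral on every null line in $H_k$.

*Inversion.* The involution $\iota(w)=w/Q(w)$ of $\Omega$ maps $\{2\langle k,w\rangle=1\}\cap\Omega$ onto $H_k\cap\Omega$. For a null vector $n$,

$$\iota(w+\lambda n)=\iota(w)+\frac{\lambda}{Q(w+\lambda n)}\Big(n-\frac{2\langle w,n\rangle}{Q(w)}w\Big),$$

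and the last vector is null. Being an involution, $\iota$ thus maps the part in $\Omega$ of a null line onto the part in $\Omega$ of a null line. Extend $\tilde\beta=\iota^*\beta$ by zero to $\mathbb R^{1+d}$. It has zero integral on every null line in the hyperplane $\{2\langle k,w\rangle=1\}$.

*Radon transform.* Let $\mathsf R\phi(\xi,q)=\int\phi(w)\,\delta_0(q-\xi\cdot w)\,dw$, with $\delta_0$ the Dirac mass. Consider the open set

$$\mathcal O=\{(\xi,q):|\xi_0|<|\xi'|,\ |\xi|<1,\ q>1/(2\delta)\}.$$

Each hyperplane $\{\xi\cdot w=q\}$ with $(\xi,q)\in\mathcal O$ is of the above form, with $k=(-\xi_0,\xi')/(2q)$. Since $d\ge2$, its tangent space is spanned by null vectors. Foliating it by parallel null lines shows that the covector $(\mathsf R\tilde\beta_i)_{0\le i\le d}$ is parallel to $\xi$. Since $\mathsf R(\partial_i\phi)=\xi_i\partial_q\mathsf R\phi$, every component $\phi$ of $d\tilde\beta$ satisfies $\mathsf R\phi=0$ on $\mathcal O$.

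*Moments.* We have $\partial_q\mathsf R(w_i\phi)=-\partial_{\xi_i}\mathsf R\phi$, and $\mathsf R(w_i\phi)=0$ for large $q$. By induction, every polynomial multiple of $\phi$ has zero transform on $\mathcal O$. So $\phi$ vanishes on all these hyperplanes, and they cover $\{|w'|>1/(2\delta)\}$.

Thus $d\beta=0$ where $0<Q(z)<2\delta|x|$. This includes all points with $|x|\ge r$ and $0<|x|-t<\delta$. Consequently $d\alpha=0$, and in particular $\partial_tA=0$, on $\{|x|-t<\delta\}$. Since $A=0$ for large $t$, it vanishes on this set. ∎

Let $\omega_1\subset\omega$ be open and nonempty. For $S\in C_c^\infty((0,\infty)\times\omega_1\times\{1<|p|<2\})$, define $g$ and $j^S$ by

$$\partial_tg+\frac p{|p|}\cdot\nabla_xg=S,\qquad g(0)=0,\qquad j^S=\int\frac p{|p|}\,g\,dp .$$

**Lemma 8.** *Let $\bar J\in L^2(0,T_1;H^s)$ vanish for $t<L(\omega_1)$. Then $\bar J$ is a limit in this space of currents $J_1+j^S$, with $J_1\in C_c^\infty((0,T_1)\times\omega_1)$ and $S$ supported in $t<T_1$.*

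*Proof.* Let $A\in L^2(0,T_1;H^{-s})$ annihilate all these currents. Extend it by zero in time and lift it to $\mathbb R^{1+d}$. It vanishes over $\omega_1$. It also annihilates every $j^S$, with no restriction on the times in $\operatorname{supp}S$: cut $S$ off just before $T_1$ and pass to the limit.

Let $B(x_0,2r)$ lie in the lift of $\omega_1$, and let $A^\delta$ be a mollification of $A$ at scale $\delta<r$. By translation invariance, $A^\delta$ annihilates $j^S$ whenever $S$ is supported in $\{t>\delta,\ |x-x_0|<r\}$. With $\theta=p/|p|$, this says

$$\iiint S(t,x,p)\int_0^\infty A^\delta(t+\lambda,x+\lambda\theta)\cdot\theta\,d\lambda\;dt\,dx\,dp=0 .$$

Lemma 7 gives $A^\delta=0$ for $t>\delta+|x-x_0|$. Letting $\delta\to0$ and varying $x_0$, we get $A=0$ for $t>L(\omega_1)$. So $A$ annihilates $\bar J$, and the Hahn–Banach theorem concludes the proof. ∎

## 4. Packets

We split the particles into finitely many *packets* $g_i(t,x,p)$, with smooth weights $\chi_i(t)\in[0,1]$. They solve

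$$
\begin{gathered}
\partial_tg_i+V_i\cdot\nabla_xg_i+\varepsilon_i(E+V_i\times B)\cdot\nabla_pg_i=S_i,\\
\partial_tW=\mathcal MW-\Big(J+\sum_i\chi_ij_i,\ 0\Big),\qquad j_i=\int V_ig_i\,dp,\quad \rho_i=\int g_i\,dp .
\end{gathered}\tag{3}
$$

Here $J,S_i\in C_tH^s$ are given, and $g_i(0)\in H^s$ and $S_i$ have compact support. Gauss's law is not imposed. There are two kinds of packets.

* For a *plasma packet*, $\varepsilon_i=1$ and $V_i=\hat p$.
* For a *beam packet*, $\varepsilon_i=\varepsilon\in[0,1]$ and $V_i=\zeta(|p|)\,p/\sqrt{\varepsilon^2+|p|^2}$. The smooth function $\zeta$ vanishes near $0$ and equals $1$ on $[1/2,\infty)$.

If $\varepsilon>0$ and a beam packet stays in $|p|\ge1/2$, then $f_i(t,x,v)=\varepsilon^dg_i(t,x,\varepsilon v)$ solves the Vlasov equation of (1), with the rescaled source. It has charge density $\rho_i$ and current $j_i$. For plasma packets put $f_i=g_i$.

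### Energy estimates

The $V_i$ and their derivatives are bounded uniformly in $\varepsilon$, and the transport fields are divergence free. Write $\mathbf u=((g_i),W)$ and $s'=s-1/4$. While the packets are supported in $|p|\le R$,

$$\|\mathbf u(t)\|_s\le\|\mathbf u(0)\|_s+C_R\int_0^t\Big((1+\|\mathbf u\|_{s'})\|\mathbf u\|_s+\|J\|_s+\sum_i\|S_i\|_s\Big).\tag{4}$$

Indeed, each nonlinear commutator term is a bounded function of $p$ times a product of factors in $H_x^{s-k}$ and $L_p^2H_x^{k-1}$, with $1\le k\le s$. We have $H^a\cdot H^b\subset L^2$ on $\mathbb T^d$ when $a,b\ge0$ and $a+b>d/2$. Since $s-5/4>d/2$, one of the two indices can be lowered by $1/4$.

Take two solutions with the same $S_i,\chi_i$, and with bounded $H^s$ norms and supports. The $L^2$ estimate and the embedding $H^2\subset L_x^\infty L_p^2$ give

$$\sup_t\|\mathbf u-\mathbf u'\|_0\le C\big(\|\mathbf u(0)-\mathbf u'(0)\|_0+|\varepsilon-\varepsilon'|+\|J-J'\|_{L^1L^2}\big).\tag{5}$$

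The standard local theory [Ka, As], which rests on these estimates, gives a unique solution in $C_tH^s$. It continues while its $H^s$ norm is bounded. If $J,S_i\in X^s$, differentiating the equations in time gives $\mathbf u\in X^s$.

**Lemma 9.** *Let $\mathbf u$ solve (3) on $[0,T]$ with $\varepsilon=0$. Perturb only $\varepsilon$, $W(0)$ and $J$, and let*

$$e=\varepsilon'+\|W'(0)-W(0)\|_s+\|J'-J\|_{L^1H^s}.$$

*For small $e$, the new solution exists on $[0,T]$, with uniformly bounded $H^s$ norm and support. Its characteristics converge uniformly to those of $\mathbf u$ as $e\to0$.*

*Proof.* As long as $\|\mathbf u'-\mathbf u\|_{s'}\le1$, the field is bounded, so the supports are bounded. Then (4) bounds $\|\mathbf u'\|_s$. Interpolation with (5) gives $\|\mathbf u'-\mathbf u\|_{s'}\le Ce^{1/(4s)}$, which closes the continuity argument. Finally, $W$ is Lipschitz in $x$ and $W'\to W$ uniformly, so Gronwall's lemma applies to the characteristics. ∎

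### Removing a packet

Let $\tilde\omega\subset\mathbb R^d$ be the lift of $\omega$. A *cell* is an open ball of radius less than $1/2$ whose closure lies in $\tilde\omega$.

The *origin* of a packet is the compact set $(\{0\}\times\operatorname{supp}g_i(0))\cup\operatorname{supp}S_i$. When the origin is small we lift it to $\mathbb R^d$. The packet is then the periodization of a compactly supported solution on $\mathbb R^d\times\mathbb R^d$.

The packet is *removed in the cell $D_i$* if there is an interval $[a_i,b_i]$, later than its origin, such that:

* $\chi_i=1$ for $t\le a_i$, and $\chi_i=0$ for $t\ge b_i$;
* all characteristics issued from its origin lie over $D_i$ during $[a_i,b_i]$.

This property is stable under uniformly small changes of the characteristics.

We use the following *splitting principle*. In a given field, suppose that an origin lies in $\{t\le t'\}$, and that each characteristic issued from it visits $\omega$ during $(t',t'')$. Then the data and source split into finitely many packets, each removed in a cell during $(t',t'')$. This follows from continuity of the flow, compactness, and a smooth partition of unity.

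## 5. Emptying the torus

Fix $\mu\in C_c^\infty(\omega)$ with $\int\mu=1$. For given $M$ and $\int B$, define the state

$$u_*=(M\mu Z_0,\ W_*),\qquad W_*=\Big(E_*,\int B\Big),\qquad E_*=M\nabla\Delta^{-1}(\mu-1).$$

Then $\mathcal MW_*=0$ and $PW_*=0$.

Fix also a smooth unit-speed curve $\gamma:[0,\infty)\to\mathbb R^d$ and a length $\ell$ such that every translate of $\gamma([0,\ell])$ meets $\tilde\omega$. Any curve that is dense enough modulo $\mathbb Z^d$ will do. Under GCC we may take a straight line and any $\ell>T_G$.

**Proposition 10.** *Let $\omega_1\subset\omega$ be open and nonempty. Suppose a trajectory of duration greater than $L(\omega_1)$ starts from $u_0$. Let $T_1>L(\omega_1)+\ell$.*

*(i) A trajectory of duration $T_1$ starts from $u_0$.*

*(ii) Let $T_2>T_1+2L$, and suppose every light ray issued from $(0,T_1)\times\omega_1$ visits $\omega$ during $(T_1,T_2)$. Then there are $\eta_0>0$ and a continuous map $\mathcal C$ from $\{h\in\mathcal H^s:\|h\|_s\le\eta_0\}$ into a compact subset of $\mathcal H^s$, with the following property. For each such $h$, a trajectory of duration $T_2$ joins*

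$$u_0+h\quad\text{to}\quad u_*+U(T_2)h+\mathcal C(h),$$

*and has $f=M\mu Z_0$ near $t=T_2$.*

*Proof.* Denote the given trajectory by $(f^\circ,E^\circ,B^\circ)$, with charge density $\rho^\circ$ and current $j^\circ$.

**Step 1: sweeping with a fictitious current.** Choose $L(\omega_1)<t_1<t_2<t_3$, with $t_2$ less than the given duration and $t_3+\ell<T_1$. Choose smooth functions as follows:

* $\psi(t)=1$ for $t\le t_1$, and $\psi(t)=0$ for $t\ge t_2$;
* $a(t)=0$ for $t\le t_2$, and $a(t)=\gamma'(t-t_3)$ for $t\ge t_3$;
* $\kappa\in C_c^\infty(\omega)$ equals $1$ near the spatial support of the given control.

For large $N$, set

$$\bar E=\psi E^\circ+Na'(t),\qquad\bar B=\psi B^\circ-\int_0^t\psi'B^\circ .$$

Then $\partial_t\bar B+\operatorname{curl}\bar E=0$. Using $\operatorname{curl}B^\circ=\partial_tE^\circ+j^\circ$, we find

$$\operatorname{curl}\bar B-\partial_t\bar E=\psi j^\circ-2\psi'E^\circ-Na''+\int_0^t(\psi''E^\circ-\psi'j^\circ)\in C_tH^s.\tag{6}$$

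Solve the linear Vlasov equation in this field, with initial value $(1-\kappa)f_0$ and source $-\psi(\hat v\cdot\nabla\kappa)f^\circ$. For $t\le t_1$ the solution is $(1-\kappa)f^\circ$.

The fields $\psi E^\circ$ and $\bar B$ are bounded independently of $N$. Hence on every characteristic issued from the origin of this solution, the momentum is $Na(t)+O(1)$, uniformly. On $[t_3,T_1]$ its position therefore satisfies

$$x(t)=x(t_3)+\gamma(t-t_3)-\gamma(0)+O(1/N).$$

By compactness, every translate of $\gamma([0,\ell])$ meets a fixed compact subset of $\omega$. Fix $N$ so large that all these characteristics visit $\omega$ during $(t_2,T_1)$. Split the solution into plasma packets that are removed in cells during that interval, and let $\bar j_i$ be their currents.

These packets and $(\bar E,\bar B)$ solve (3) with $J=\psi\kappa j^\circ+\bar J$, where

$$\bar J=\operatorname{curl}\bar B-\partial_t\bar E-\psi\kappa j^\circ-\sum_i\chi_i\bar j_i .$$

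By (6), $\bar J\in C_tH^s$ and $\bar J=0$ for $t\le t_1$.

**Step 2: replacing the fictitious current by a beam.** By Lemmas 8 and 9, we can replace $\bar J$ by a current $J_1+j^S$ so that the solution still exists on $[0,T_1]$, and each plasma packet is still removed in its cell. Fix $J_1$ and $S$.

Regard $j^S$ as the current of a beam packet with $\varepsilon=0$ and weight $1$. We now have a solution of (3) whose external current

$$J=\psi\kappa j^\circ+J_1\tag{7}$$

is supported in $\omega$.

**Step 3: turning packets into a trajectory.** Consider any solution of (3) and (7) with initial field $W_0+h$, $h\in\mathcal H^s$, and with the plasma packets above. Assume that:

* each beam packet starts from zero, has a smooth source compactly supported over $\omega$, and stays in $|p|\ge1/2$;
* each packet is removed in a cell or has weight $1$;
* $J_1$ vanishes at $t=0$ and is compactly supported over $\omega$, and $J_1,\operatorname{div}J_1\in X^s$.

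Define the defect in Gauss's law by

$$\sigma=\operatorname{div}E+M-\sum_i\chi_i\rho_i-\psi\kappa\rho^\circ .$$

Then $\sigma(0)=0$, and

$$\partial_t\sigma=-\operatorname{div}J_1-\sum_i\Big(\chi_i'\rho_i+\int S_i\,dp\Big)-\psi'\kappa\rho^\circ-\psi\nabla\kappa\cdot j^\circ .$$

So $\sigma$ belongs to $X^s$ and is compactly supported over $\omega$. If $\varepsilon>0$, put

$$f=\sum_i\chi_if_i+\psi\kappa f^\circ+\sigma Z_0+J_1\cdot Z.\tag{8}$$

Then $f\in X^s$, $f(0)=f_0$, $\rho_f=\operatorname{div}E+M$ and $j_f=J+\sum\chi_ij_i$. The Vlasov operator applied to $\chi_if_i$ gives the source of $f_i$ plus $\chi_i'f_i$. Both are supported over $\omega$, as are the other terms of (8). Hence $(f,W)$ is a trajectory.

By Lemma 9, we may take $\varepsilon>0$ small in the solution of Step 2. This proves (i).

**Step 4: removing the beams.** Return to $\varepsilon=0$ and $h=0$. Under the hypothesis of (ii), split the beam into packets that are removed in cells during $(T_1,T_2)$. After $T_1$ the plasma packets have weight zero, and the beams do not feel the field. So only linear equations remain, and the solution extends to $[0,T_2]$.

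At time $T_2$ all packets are gone. It remains to correct

$$\Lambda(E)=\Big(\operatorname{div}E,\int E\Big).$$

In general, currents supported in $\omega$ cannot do this alone. For instance, they cannot move charge between components of $\omega$.

For a compactly supported function $\nu$ on $\mathbb R^d$, put

$$[\nu]=\Big(\sum_{k\in\mathbb Z^d}\nu(\cdot+k),\ -\int x\,\nu\,dx\Big).$$

If $F$ is a compactly supported vector field with periodization $F^{\rm per}$, then $\Lambda(F^{\rm per})=[\operatorname{div}F]$. For each lifted packet, define its emitted and deposited charge densities by

$$\nu_i^0=\rho_i(0)+\iint S_i\,dp\,dt,\qquad \nu_i=-\int\chi_i'\rho_i\,dt .$$

The first is independent of $\varepsilon$ and of the field. The second belongs to $H^s$ and is supported in $D_i$. The continuity equation gives $\operatorname{div}\int\chi_ij_i\,dt=\nu_i^0-\nu_i$. Therefore

$$\int\nu_i=\int\nu_i^0,\qquad \Lambda(E(T_2))=\Lambda(E_0)-\Lambda\Big(\int_0^{T_2}J\,dt\Big)+\sum_i[\nu_i-\nu_i^0].\tag{9}$$

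These identities hold for any $\varepsilon$ and $h$ for which all packets are removed in their cells.

For the present solution,

$$\Lambda(E_*)-\Lambda(E(T_2))=\Big(M\mu-\sigma(T_2),\ -\int E(T_2)\Big)=[\nu]$$

for some $\nu\in H^s$ with compact support in $\tilde\omega$ and $\int\nu=0$. To find $\nu$, first lift $M\mu-\sigma(T_2)$ with a partition of unity. Then adjust the second component with the functions $\tilde\mu(\cdot-e_k)-\tilde\mu$, where $\tilde\mu$ is a compactly supported lift of $\mu$ and $(e_k)$ is the standard basis. Their brackets are $(0,-e_k)$.

**Step 5: transporting the missing charge.** Write $\nu=\sum_m\nu^m$, a finite sum with $\nu^m$ supported in a cell $D^m$, the centres $y_m$ being distinct. Join two centres when their distance is less than $T_2-T_1$.

After adding finitely many cells with $\nu^m=0$, this graph is connected. Indeed, walk from one centre to another in steps of length at most $\delta$, and replace each intermediate point by a point of $\tilde\omega$ within $L+\delta$ of it. Consecutive points are then within $2L+3\delta<T_2-T_1$, for small $\delta$.

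Since $\sum_m\int\nu^m=0$, we can assign numbers $q_e$ to the oriented edges of a spanning tree so that inflow minus outflow at $m$ equals $\int\nu^m$. For each edge $e$ from $y_m$ to $y_{m'}$, add a beam packet whose source has integral $q_e$. Concentrate the source just after time $T_1$, near $y_m$, and near the direction $y_{m'}-y_m$. The packet is then emitted in $D^m$ and can be removed in $D^{m'}$ before $T_2$. At $\varepsilon=0$, these packets do not affect the removal or the deposits of the old ones.

**Step 6: conclusion.** Apply Lemma 9 to the whole system on $[0,T_2]$. Fix $\varepsilon>0$ and $\eta_0>0$ so small that, for $\|h\|_s\le\eta_0$, the solution exists, the beams stay in $|p|\ge1/2$, and all packets are removed in their cells. Denote its electric field by $E^h$ and its deposits by $\nu_i^h$. By (9),

$$\Lambda(E_*)-\Lambda(E^h(T_2))=\sum_{i\ \rm old}[\nu_i-\nu_i^h]+\sum_m\Big[\nu^m-\sum_{e\text{ into }m}\nu_e^h+\sum_{e\text{ out of }m}\nu_e^0\Big].$$

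Each function in brackets has integral zero and compact support in a fixed cell. It is bounded in $H^s$, and by (5) it depends continuously on $h$ in $L^2$.

On a ball $D$, Bogovskii's operator is a linear right inverse of the divergence on functions of integral zero. It is bounded from $H_0^k(D)$ to $H_0^{k+1}(D)$ for all integers $k\ge0$ [Ga, §III.3]. Apply it to each function in brackets, sum, and periodize. This gives a vector field $F^h$, compactly supported in $\omega$, with

$$\Lambda(F^h)=\Lambda(E_*)-\Lambda(E^h(T_2)).$$

It is bounded in $H^{s+1}$ and depends continuously on $h$ in $L^2$.

Add $-\phi(t)F^h$ to $J_1$, where $\phi$ is smooth, has integral $1$, and is supported strictly between the last removal and $T_2$. Now $\Lambda(E(T_2))=\Lambda(E_*)$. By Step 3 we obtain a trajectory with $f=M\mu Z_0$ near $T_2$ and $W(T_2)-W_*\in\mathcal H^s$. Thus $W(T_2)-W_*=PW(T_2)=U(T_2)h+\mathcal C(h)$, where

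$$\mathcal C(h)=U(T_2)PW_0-\int_0^{T_2}U(T_2-t)P(j_f,0)\,dt .$$

The only parts of $j_f$ that depend on $h$ are $-\phi F^h$ and the currents of the $\chi_if_i$. Since $\varepsilon$ is fixed, Lemma 6 applies to each $\chi_if_i$, uniformly in $h$. So $\mathcal C(h)-\mathcal C(0)$ is bounded in $H^{s+1}$. It is continuous in $L^2$ by (5). Interpolation and Rellich's theorem give continuity and compactness in $\mathcal H^s$. ∎

## 6. Proof of Theorem 1

With $m$ as in Lemma 5, the choice $f=M\mu Z_0+(\operatorname{curl}m)\cdot Z$ gives trajectories of duration $\tau$

$$\text{from }u_*+Y\text{ to any point of }u_*+U(\tau)Y+\mathcal R_\tau,\qquad Y\in\mathcal H^s.\tag{10}$$

Near their endpoints, $f=M\mu Z_0$ and the field evolves freely. The same holds at the end of the trajectories of Proposition 10(ii). The concatenations below therefore belong to $X^s$.

**Part (a).** Since $T>6T_G\ge2L+5T_G$, we can choose

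$$\ell>T_G,\qquad T_1>L+\ell,\qquad T_2>T_1+T_G,\qquad \tau=T-2T_2>T_G .$$

Proposition 10(ii) applies with $\omega_1=\omega$ and $h=0$. It joins $u_0$ to some $u_*+Y_0$, with $Y_0\in\mathcal H^s$. Applied to $u_1^\dagger$ and reversed, it joins some $u_*+Y_1$ to $u_1$. By Lemma 5 and (10), $u_*+Y_0$ can be joined to $u_*+Y_1$ in time $\tau$.

**Part (b).** By Proposition 10(i) with $\omega_1=\omega$, trajectories of arbitrarily long duration start from $u_0$ and from $u_1^\dagger$. We may therefore apply the proposition with any $\omega_1$. Take $\omega_1=B(x_0,r)$ with $B(x_0,2r)\subset\omega$, and $T_1=1+\ell$.

By the pigeonhole principle there is $n_0=n_0(r,d)$ such that every $\theta$ admits $1\le n\le n_0$ with $\operatorname{dist}(nT_1\theta,\mathbb Z^d)<r$. A ray issued from $\omega_1$ at time $t\in(0,T_1)$ in direction $\theta$ is then in $\omega$ at time $t+nT_1$. So Proposition 10(ii) applies with $T_2=(n_0+1)T_1+2$.

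Put $T_*=2T_2+2$. For $T>T_*$, let $\tau=T-2T_2>2L$. Join $u_0$ to $u_*+Y_0$ as before. Shrink $\eta$ if necessary, and let $\mathcal B$ be the closed ball of radius $\eta$ in $\mathcal H^s$. By reversal, for $h\in\mathcal B$ a trajectory of duration $T_2$ joins

$$u_*+U(\tau)Y_0+U(-T_2)h+\mathcal K(h)\quad\text{to}\quad u_1+h,$$

where $\mathcal K:\mathcal B\to\mathcal H^s$ is continuous with relatively compact range. By (10), it suffices to find $h\in\mathcal B$ with

$$U(-T_2)h+\mathcal K(h)\in\mathcal R_\tau.\tag{11}$$

Since $\mathcal R_\tau$ is dense, finitely many open balls of radius $\eta$ with centres $y_k\in\mathcal R_\tau$ cover $\overline{\mathcal K(\mathcal B)}$. On this compact set define

$$\pi(y)=\frac{\sum_k(\eta-\|y-y_k\|_s)_+\,y_k}{\sum_k(\eta-\|y-y_k\|_s)_+}.$$

Then $\pi$ is continuous, takes values in $\mathcal R_\tau$, and satisfies $\|\pi(y)-y\|_s\le\eta$. The map

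$$h\mapsto U(T_2)\big(\pi(\mathcal K(h))-\mathcal K(h)\big)$$

is a continuous compact map of $\mathcal B$ into itself. By Schauder's theorem it has a fixed point, which satisfies (11). The resulting trajectory ends at $(f_1,W_1+h)$. ∎

## 7. Proof of Proposition 2

**Part (i).** Take $G=0$, and let $R(t)$ bound the momentum support. The energy estimates of Section 4 give, uniformly in $c\ge1$,

$$\tfrac d{dt}\|f\|_s\le C(1+\|W\|_s)\|f\|_s,\qquad \tfrac d{dt}\|W\|_s\le CR(t)^{1+d/2}\|f\|_s,\qquad R'(t)\le C\|W\|_s .$$

While $t\le1/c$ and $\|W\|_s\le(N+1)c$, we get $\|f\|_s\le C_N\|f_0\|_s$ and $R(t)\le R+C_N$. Hence $\|W\|_s\le Nc+C_{R,N}\kappa_0c$. For small $\kappa_0$ the solution therefore exists up to time $1/c>L/c$.

**Part (ii).** We use the theorem of Glassey and Schaeffer [GSc], in the form with external currents proved by Weber [We]:

> On $\mathbb R^2$, let $0\le f_0\in C_c^2$ and $E_0,B_0\in C_b^3$, with $\operatorname{div}E_0=\rho_{f_0}$. Add to $j_f$ a smooth external current with compact support in $x$. Then on every bounded time interval there is a $C^1$ solution with $f$ compactly supported.

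We must account for the torus and the background. Suppose the uncontrolled periodic solution has finite lifespan $T^+$. Take $R>T^++4$, and a smooth compactly supported gradient field $E_b$ equal to $Mx/2$ on $B(0,R+1)$. Regard the periodic data as data on a larger torus containing $\operatorname{supp}E_b$.

Let $b(t)\in[0,1]$ be smooth, equal to $1$ for $t\le-\delta$ and to $0$ for $t\ge0$. Solve backwards from $t=0$ with the external current $-b'E_b$. In the unknown $E-bE_b$, this is system (1) with the additional force $bE_b$. That force is bounded in $H^s$ independently of $\delta$, so the solution exists on $[-\delta,0]$ for some small $\delta<1$. At time $-\delta$ we have $f\ge0$, and $\operatorname{div}E=\rho_f$ on $B(0,R+1)$.

Multiply the data at time $-\delta$ by a cutoff $0\le\vartheta\in C_c^\infty(B(0,R+1))$ equal to $1$ on $B(0,R)$. Restore Gauss's law by adding to $\vartheta E$ the field

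$$x\int_0^1w(\lambda x)\,\lambda\,d\lambda,\qquad w=-\nabla\vartheta\cdot E.$$

This field has divergence $w$ and vanishes on $B(0,R)$. Since $s\ge5$, the resulting data satisfy the hypotheses of the quoted theorem. Apply it with the external current $-b'E_b$.

By the $L^2$ estimate (5) on a backward light cone, the solution on $\mathbb R^2$ agrees with ours in $\{|x|<R-t-\delta\}$. This cone contains $[0,T^+)\times[0,1]^2$. So the periodic solution has bounded momentum support and bounded $W^{1,\infty}$ norm up to $T^+$. Moser's commutator estimate then gives $\frac d{dt}\|(f,W)\|_s\le C\|(f,W)\|_s$, which contradicts $T^+<\infty$. ∎

Corollary 4 follows from Theorem 1(a), Proposition 2(ii) and Theorem 3.
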